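# Quasiconformal invariance of the Godbillon–Vey classes in every codimension

Claude

*Autonomous unpublished manuscript*

## Introduction

In this paper we show that the Godbillon–Vey class of a smooth foliation, of arbitrary codimension, is unchanged by bi-Lipschitz or quasiconformal changes of the transverse structure.

The definition of this class [G-V] uses two transverse derivatives of the holonomy, and it is an old problem to decide how much of the smooth structure it remembers (cf. [G]). In codimension one it is preserved by $C^1$ conjugacies ([R], see also [G-T]) and by absolutely continuous ones [H-K2]. For piecewise $C^2$ foliations it is not a topological invariant [G]. In higher codimension, invariance under $C^1$ conjugacies was proved by Asuke [A]. We know of no published result for general foliations of codimension $q\ge 2$ which allows a conjugacy that is not $C^1$, even a Lipschitz one.

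Let $\varphi:(M,F)\to(M',F')$ be a leaf preserving homeomorphism between smooth foliations of codimension $q$. Suppose that its transverse components belong to the Sobolev space $W^{1,p}_{\rm loc}$, $p=\max(1,q-1)$, and that they and their inverses preserve null sets. We shall prove that

$$\varphi^*\,{\rm gv}_I(F')={\rm gv}_I(F)\quad\text{in } H^*(M,\mathbb R) \tag{1}$$

for all the generalized Godbillon–Vey classes ${\rm gv}_I=[h_1h_Ic_1^q]$. No compactness is assumed, and along the leaves $\varphi$ need only be continuous. Transversally bi-Lipschitz and quasiconformal homeomorphisms satisfy the hypothesis. For $q=1$ it reduces to absolute continuity in both directions, so (1) extends the theorem of Hurder and Katok, for smooth foliations, to every codimension.

The class is the product of a leafwise factor $h_1h_I$ and a transverse factor $c_1^q$. This separation goes back to Duminy and was developed in [H-H]. The leafwise factor depends only on the measurable class of the derivative cocycle [H-K1]. The transverse factor does not, and we shall exchange its $q$ terms one at a time, moving each of them into the leafwise position by an integration by parts. For $q\geq2$ this produces mixed forms $c_1^{q-b}(c_1')^{b}$, which are smooth for neither structure.

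The proof accordingly has two steps. We first show, by degree theory, that the mixed forms are integrable and obey Stokes' formula. We then show that, when multiplied by such a form, the leafwise factor is insensitive to an unbounded measurable change of transverse metric. This second step is a version of the invariance of the Weil measures of [H-K1]. It uses the nonpositive curvature of the space of transverse metrics, as does the construction of the transverse fundamental class in [Co].

Continuity of $\varphi$ cannot be omitted. For foliated bundles we show that a discontinuous conjugacy still preserves the fiber integrals of the classes if it belongs to $W^{1,q}$. In the appendix we show that for $q=2$ this fails for every smaller exponent. We do not settle invariance under arbitrary homeomorphisms, nor under absolutely continuous ones without a Sobolev condition. The method also says nothing about classes involving Chern monomials other than $c_1^q$.

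## I. Notations

Manifolds are smooth, second countable and without boundary. We let $F$ be a $C^\infty$ foliation of codimension $q$ on $M$ and $Q=TM/TF$. Distinguished coordinates are written $(x,y)$, $y\in\mathbb R^q$, the plaques being the sets $y={\rm const}$. The leafwise differential is $d_F$.

We let $\mathcal I$ be the ideal of forms generated locally by the $dy^j$, and use the same letter when the coefficients are only measurable. One has

$$\mathcal I^{q+1}=0. \tag{1}$$

Thus for $\nu\in\mathcal I^q$ the product $\beta\wedge\nu$ depends only on the restriction of $\beta$ to the leaves, and it makes sense for a leafwise form $\beta$.

Forms with locally integrable coefficients are viewed as currents. By de Rham's theorems [dR], currents compute $H^*(M,\mathbb R)$, and a current is exact if and only if it annihilates all closed test forms. In particular a weak limit of exact currents is exact.

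Let $\nabla$ be a Bott connection on $Q$, $\rho$ a smooth metric on $Q$, and $\nabla^0$ the mean of $\nabla$ and its adjoint. Let $R_t$ be the curvature of $t\nabla+(1-t)\nabla^0$. For odd $i\le q$ one sets (cf. [B])

$$c_i={\rm tr}\,R_1^{\,i},\qquad h_i=i\int_0^1{\rm tr}\big((\nabla-\nabla^0)R_t^{\,i-1}\big)\,dt .$$

Then

$$dh_i=c_i\in\mathcal I^{\,i}. \tag{2}$$

For a set $I$, possibly empty, of odd integers between $3$ and $q$, let $h_I$ be the ordered product of the $h_i$, $i\in I$. The class

$${\rm gv}_I(F)=[h_1\wedge h_I\wedge c_1^q] \tag{3}$$

is independent of the choices. For $I=\emptyset$ it is the Godbillon–Vey class, up to a nonzero universal constant.

Let $P$ be the space of positive definite $q\times q$ matrices. It is a Hadamard manifold for the metric ${\rm tr}(\rho^{-1}d\rho\,\rho^{-1}d\rho)$, and $GL(q,\mathbb R)$ acts on it by the isometries $\rho\mapsto A^t\rho A$. In a distinguished chart, a metric on $Q$ is a map $\rho$ with values in $P$. Along the leaves one has $\nabla=d_F$ and $\nabla^0=d_F+\frac12\rho^{-1}d_F\rho$, hence

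$$h_i|_F=\rho^*w_i,\qquad w_i=a_i\,{\rm tr}(\rho^{-1}d\rho)^{2i-1}, \tag{4}$$

with universal constants $a_i$. Here and below, forms on $P$ are pulled back along the leaves only. The $w_i$ are closed and $GL(q,\mathbb R)$-invariant, and therefore bounded. We let $w_I$ be the product of the $w_i$, $i\in I$. Objects attached to a second foliation $(M',F')$ of codimension $q$ carry a prime.

A homeomorphism $\varphi:M\to M'$ which maps leaves onto leaves has, in small distinguished charts, the form

$$\varphi(x,y)=(\varphi_0(x,y),f(y)), \tag{5}$$

where $f$ is a homeomorphism between connected open subsets of $\mathbb R^q$.

**Definition 1.** *We say that $\varphi$ is* admissible *if each $f$ belongs to $W^{1,p}_{\rm loc}$, $p=\max(1,q-1)$, and if $f$ and $f^{-1}$ map null sets to null sets.*

We need two known facts about such an $f:V\to f(V)$. The first is the change of variables formula [Ha], valid for injective maps of class $W^{1,1}_{\rm loc}$ which map null sets to null sets:

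$$\int_V(\psi\circ f)\,|\det Df|\,dy=\int_{f(V)}\psi\,dy'\qquad(\psi\ge0\ \text{measurable}). \tag{6}$$

It shows that $\det Df$ is locally integrable. Since $f^{-1}$ preserves null sets, it also shows that $\det Df\neq0$ almost everywhere.

The second is the theorem of Hencl and Malý [H-M]. Let $\sigma=\pm1$ be the topological degree of a homeomorphism of class $W^{1,s}_{\rm loc}$, where $s>\lfloor q/2\rfloor$, or $s=1$ and $q\le3$. Then

$$\sigma\det Df\ge0\quad\text{almost everywhere}. \tag{7}$$

Our exponent $p$ satisfies one of these two conditions for every $q$.

## II. Pull-back of forms by an admissible homeomorphism

We begin with the local statement. Let $f:V\to\mathbb R^q$ be as in Definition 1 of section I, let $U$ be an open set of a Euclidean space, and put

$$k:U\times V\to U\times V\times\mathbb R^q,\qquad k(x,y)=(x,y,f(y)). \tag{1}$$

For a smooth form $\alpha$ we define $k^*\alpha$ almost everywhere by means of $Df$.

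**Lemma 1.** *For any smooth form $\alpha$ defined near the image of $k$, the form $k^*\alpha$ is locally integrable and $d\,k^*\alpha=k^*d\alpha$ in the sense of currents.*

*Proof.* The minors of $Df$ of order at most $q-1$ are locally integrable because $f\in W^{1,p}_{\rm loc}$. So is the determinant, by (6) of section I. This gives the first assertion.

The second assertion is local, so we may assume that $\alpha$ is defined everywhere. Let $f_\varepsilon$ be mollifications of $f$. They converge to $f$ locally uniformly and in $W^{1,p}_{\rm loc}$. Let $k_\varepsilon$ be the corresponding maps (1). Since $k_\varepsilon^*$ commutes with $d$, it is enough to show that $k_\varepsilon^*\alpha\to k^*\alpha$ weakly for every $\alpha$.

Let $y'$ denote the coordinate of the last factor in (1). If $\alpha$ is a monomial with at most $p$ factors $dy'^j$, the convergence holds in $L^1_{\rm loc}$. There remains the case where $q\ge2$ and $\alpha$ contains all the $dy'^j$. Its pull-backs vanish if it also contains some $dy^j$. Pairing with a test form and integrating in $x$, we are reduced to proving

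$$\int a(y,f_\varepsilon(y))\det Df_\varepsilon\,dy\ \longrightarrow\ \int a(y,f(y))\det Df\,dy \tag{2}$$

for $a\in C_c^\infty(V\times\mathbb R^q)$.

Let $b(y,y')=\int_{-\infty}^{y'^1}a(y,s,y'^2,\dots,y'^q)\,ds$. By Stokes' formula the left side of (2) equals

$$-\int (d_yb)(y,f_\varepsilon(y))\wedge df_\varepsilon^2\wedge\dots\wedge df_\varepsilon^q .$$

For $a$ supported in a fixed compact set, this is bounded by $C\|a\|_{C^1}$, uniformly in $\varepsilon$. The right side of (2) obeys the same bound. By density we may therefore assume that $a(y,y')=\chi(y)\psi(y')$, with $\chi,\psi$ smooth of compact support and $\chi\ge0$.

For a regular value $t>0$ of $\chi$, let $V_t=\{\chi>t\}$ and

$$D_\varepsilon(t,y')=\deg(f_\varepsilon,V_t,y'),\qquad D(t,y')=\sigma\,1_{f(V_t)}(y').$$

Since $\chi=\int_0^\infty1_{V_t}\,dt$, the left side of (2) is $\iint\psi\,D_\varepsilon\,dy'\,dt$. By (6) and (7) of section I, the right side is $\iint\psi\,D\,dy'\,dt$. We shall show that $D_\varepsilon\to D$ in $L^1(dy'\,dt)$.

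Let $\delta_\varepsilon$ be the maximum of $|f_\varepsilon-f|$ on the support of $\chi$, and let $E_\varepsilon(t)$ be the closed $\delta_\varepsilon$-neighborhood of $f(\partial V_t)$. By homotopy invariance of the degree, $D_\varepsilon(t,\cdot)=D(t,\cdot)$ outside $E_\varepsilon(t)$. The measures $|E_\varepsilon(t)|$ are uniformly bounded. They tend to $0$ for each regular value $t$, because $f(\partial V_t)$ is a compact null set.

For a smooth vector field $\xi$ on $\mathbb R^q$ one has

$$\int D_\varepsilon(t,y')\,{\rm div}\,\xi\;dy'=\int_{\partial V_t}f_\varepsilon^*(i_\xi\,dy').$$

Hence the compactly supported function $D_\varepsilon(t,\cdot)$ has total variation at most $C\,m_\varepsilon(t)$, where

$$m_\varepsilon(t)=\int_{\partial V_t}|Df_\varepsilon|^{q-1}.$$

By the Sobolev inequality, its norm in $L^{q/(q-1)}$ is also bounded by a constant times $m_\varepsilon(t)$. Hölder's inequality then gives

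$$\int|D_\varepsilon(t,y')-D(t,y')|\,dy'\ \le\ |E_\varepsilon(t)|+C\,|E_\varepsilon(t)|^{1/q}\,m_\varepsilon(t). \tag{3}$$

Since $|Df_\varepsilon|^{q-1}$ converges in $L^1_{\rm loc}$, the coarea formula shows that $m_\varepsilon$ converges in $L^1(dt)$. By dominated convergence, the integral of (3) over $0<t<\max\chi$ tends to $0$. ∎

Next we remove the irregularity of $\varphi$ along the leaves, without changing its transverse components.

**Lemma 2.** *There is a continuous map $g:M\to M'$, homotopic to $\varphi$, which in small distinguished charts has the form*

$$g(x,y)=\big(G(x,y,f(y)),\,f(y)\big), \tag{4}$$

*where $G$ is smooth and $f$ is the transverse component of $\varphi$.*

*Proof.* Choose a Riemannian metric on $M'$. If $z$ is close enough to $m'\in M'$, then $z$ is the exponential of a unique small vector normal to $F'$ whose base point $\pi(z,m')$ lies near $m'$ on the plaque of $m'$. This defines $\pi$ on a neighborhood of the diagonal, with $\pi(m',m')=m'$. By the implicit function theorem one has, in a distinguished chart,

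$$\pi(z,m')=(\Pi(z,y'),y'),$$

where $y'$ is the transverse coordinate of $m'$ and $\Pi$ is smooth.

Let $s:M\to M'$ be a smooth map close to $\varphi$ in the Whitney $C^0$ topology, and put $g(m)=\pi(s(m),\varphi(m))$. Then (4) holds with $G(x,y,y')=\Pi(s(x,y),y')$. The map $g$ is close to $\varphi$, hence homotopic to it. ∎

We fix such a $g$ and let

$$\gamma=({\rm id},g):M\to M\times M'. \tag{5}$$

Forms on $M$ and on $M'$ are viewed as forms on the product. Thus $\gamma^*$ is the identity on forms coming from $M$.

**Proposition 3.** a) *The pointwise pull-back $\gamma^*$ takes smooth forms on $M\times M'$ to locally integrable forms on $M$. It is multiplicative and commutes with $d$.*

b) *It maps $\mathcal I$ and $\mathcal I'$ into $\mathcal I$.*

c) *For a closed form $\alpha$ on $M'$, the class of $\gamma^*\alpha$ is $\varphi^*[\alpha]$.*

*Proof.* By (4), $\gamma$ is locally the map (1) followed by a smooth map, so a) follows from Lemma 1. Assertion b) holds because $\gamma^*dy'^j=\sum_l\partial_lf^j\,dy^l$.

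By a), $g^*$ is a morphism of complexes of sheaves from $g^{-1}\Omega^*_{M'}$ to the complex of currents on $M$. Both are resolutions of the constant sheaf $\mathbb R$, on which this morphism is the identity. It therefore induces in cohomology the usual map associated with the continuous map $g$, which is $\varphi^*$. ∎

## III. Measurable transverse metrics

Let $\rho_0$ and $\rho'$ be the smooth metrics used to define $h_i$ and $h'_i$. The differential of $g$ induces almost everywhere an isomorphism of $Q$ with $g^*Q'$. We let $\rho_1$ be the metric on $Q$ obtained by pulling back $\rho'$. In distinguished charts,

$$\rho_1(x,y)=Df(y)^t\,\rho'(g(x,y))\,Df(y). \tag{1}$$

This metric is measurable, and smooth on almost every plaque. It is in general not locally bounded in $P$. However $Df(y)$ is constant on each plaque and acts on $P$ by an isometry which preserves the $w_i$. Hence

$$(\gamma^*h'_i)|_F=\rho_1^*w_i, \tag{2}$$

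and, for any Riemannian metric on $M$, the function

$$K=|d_F\rho_0|+|d_F\rho_1| \tag{3}$$

is essentially bounded on compact sets.

We call *transverse cycle* a closed, locally integrable form $\nu\in\mathcal I^q$.

**Lemma 1.** *Let $\nu$ be a transverse cycle. Let $\beta$ be a measurable leafwise form, smooth on almost every plaque, such that $\beta$ and $d_F\beta$ are locally bounded. Then $d(\beta\wedge\nu)=d_F\beta\wedge\nu$.*

*Proof.* In a chart write $\nu=\nu_y\wedge dy^1\wedge\dots\wedge dy^q$, where $\nu_y$ is a locally integrable form on the plaque of $y$. Test the equation $d\nu=0$ against products of a function of $y$ with a form in $x$ taken from a countable dense set. One finds that $\nu_y$ is closed for almost every $y$. Then $d(\beta\wedge\nu_y)=d_F\beta\wedge\nu_y$ on almost every plaque, since $\beta$ is smooth there. The bounds on $\beta$ and $d_F\beta$ allow us to integrate this identity in $y$. ∎

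**Proposition 2.** *For any transverse cycle $\nu$ and any closed invariant form $w$ on $P$, the current $(\rho_1^*w-\rho_0^*w)\wedge\nu$ is exact.*

*Proof.* At almost every point let $\rho_t$, $0\le t\le1$, be the geodesic of $P$ from $\rho_0$ to $\rho_1$, and let $r$ be its length. Changes of distinguished charts act on $P$ by isometries which are constant along plaques, so $\rho_t$ and $r$ are globally defined.

The geodesic depends smoothly on its end points, and in nonpositive curvature the norm of a Jacobi field is convex. Hence

$$|d_F\rho_t|\le K,\qquad|\partial_t\rho_t|=r,\qquad|d_Fr|\le K\ \text{ where } r>0 . \tag{4}$$

Let $\chi:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $n\ge1$ and $0\le s\le1$ put

$$H_n(s)=\rho_{\,s\chi(r/n)} .$$

On almost every plaque this is smooth, jointly with $s$. Since $r\le 2n$ wherever $\chi(r/n)$ or $\chi'(r/n)$ is nonzero, (4) gives

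$$|\partial_sH_n|\le2n,\qquad|d_FH_n|\le(1+2\sup|\chi'|)\,K. \tag{5}$$

The second bound is independent of $n$.

The leafwise form $\beta_n=\int_0^1i_{\partial_s}H_n^*w\;ds$ satisfies

$$d_F\beta_n=H_n(1)^*w-\rho_0^*w .$$

By (5), both $\beta_n$ and $d_F\beta_n$ are locally bounded. Lemma 1 shows that

$$\big(H_n(1)^*w-\rho_0^*w\big)\wedge\nu=d(\beta_n\wedge\nu). \tag{6}$$

On the set $\{r<n\}$, which is open in almost every plaque, one has $H_n(1)=\rho_1$. Thus $H_n(1)^*w\to\rho_1^*w$ almost everywhere, and by (5) the convergence is locally bounded. The left side of (6) therefore converges in $L^1_{\rm loc}$ to $(\rho_1^*w-\rho_0^*w)\wedge\nu$. This current is a limit of exact currents, hence exact. ∎

## IV. The invariance theorem

By Proposition 3 of section II, the mixed forms

$$\nu_b=\gamma^*\big(c_1^{\,q-b}\wedge(c'_1)^{b}\big),\qquad0\le b\le q, \tag{1}$$

are transverse cycles. The differentials of the $h_i$ and $h'_i$ lie in $\mathcal I$ and $\mathcal I'$, and $\mathcal I^{q+1}=0$. The same proposition therefore shows that the product of $\nu_b$ with any of the forms $h_i$ and $\gamma^*h_i'$, in any number, is again a transverse cycle.

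Fix $I$ and consider the cohomology classes

$$A_b=[h_1\wedge h_I\wedge\nu_b],\qquad B_b=[\gamma^*h'_1\wedge h_I\wedge\nu_b]. \tag{2}$$

By definition $A_0={\rm gv}_I(F)$.

We apply Proposition 2 of section III to $w=w_1$ and $\nu=h_I\wedge\nu_b$. In view of (4) of section I and (2) of section III, it gives

$$A_b=B_b,\qquad0\le b\le q. \tag{3}$$

Now let $b<q$ and $e=c_1^{\,q-b-1}\wedge(c_1')^b$. On $M\times M'$ one has

$$d(h_1\wedge h'_1\wedge h_I\wedge e)=h'_1\wedge h_I\wedge c_1\wedge e-h_1\wedge h_I\wedge c'_1\wedge e+h_1\wedge h'_1\wedge dh_I\wedge e .$$

Since $dh_I\in\mathcal I^3$, the pull-back of the last term lies in $\mathcal I^{q+2}$ and vanishes. As $\gamma^*$ commutes with $d$, we get

$$B_b=A_{b+1},\qquad0\le b<q. \tag{4}$$

Together, (3) and (4) give $A_0=B_q$.

Finally we apply Proposition 2 of section III to $w=w_I$ and $\nu=\gamma^*h_1'\wedge\nu_q$, which replaces $h_I$ by $\gamma^*h'_I$. Using Proposition 3 c) of section II, we obtain

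$$B_q=\big[\gamma^*\big(h_1'\wedge h'_I\wedge(c'_1)^q\big)\big]=\varphi^*{\rm gv}_I(F'). \tag{5}$$

We have proved:

**Theorem 1.** *Let $\varphi:(M,F)\to(M',F')$ be an admissible homeomorphism between smooth foliations of codimension $q$. Then $\varphi^*{\rm gv}_I(F')={\rm gv}_I(F)$ for every $I$. In particular $\varphi$ preserves the Godbillon–Vey class.*

**Corollary 2.** *The classes ${\rm gv}_I$ are preserved by every leaf preserving homeomorphism whose transverse components are locally bi-Lipschitz or, for $q\ge2$, locally quasiconformal.*

*Proof.* The bi-Lipschitz case is clear. A quasiconformal map between domains of $\mathbb R^q$, $q\ge2$, belongs to $W^{1,q}_{\rm loc}$, maps null sets to null sets and has a quasiconformal inverse [V]. ∎

Thus two foliations of codimension $q\geq 2$ on closed connected oriented $(2q+1)$-manifolds are never quasiconformally conjugate if their Godbillon–Vey numbers differ in absolute value. This applies for instance to the continuous families of [Ra].

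## V. Discontinuous conjugacies

Let $B$ be a connected manifold. Let $\pi_1(B)$ act by orientation preserving diffeomorphisms on two closed oriented $q$-manifolds $X$ and $X'$. We let $(M,F)$ and $(M',F')$ be the associated foliated bundles over $B$.

A *measurable conjugacy* is an equivariant bijection $f$ between invariant conull subsets of $X$ and $X'$, such that $f$ and $f^{-1}$ are measurable and preserve null sets. We embed $X'$ in some $\mathbb R^N$ to define the Sobolev classes.

**Proposition 1.** *Suppose that there is a measurable conjugacy $f\in W^{1,q}(X,X')$ with $\det Df>0$ almost everywhere. Then for every $I$ the fiber integrals agree:*

$$\int_X{\rm gv}_I(F)=\int_{X'}{\rm gv}_I(F')\quad\text{in }H^*(B,\mathbb R). \tag{1}$$

*Proof.* In flat local trivializations put $g(x,y)=(x,f(y))$. By equivariance this defines $g:M\to M'$ almost everywhere. Let $\gamma=({\rm id},g)$.

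Locally, extend smooth forms from $X'$ to $\mathbb R^N$ and mollify $f$ as a map to $\mathbb R^N$. The mollifications converge boundedly almost everywhere and in $W^{1,q}$. All their minors, having order at most $q$, converge in $L^1$. So all pull-backs converge in $L^1_{\rm loc}$, and assertions a) and b) of Proposition 3 of section II hold.

Since $X'$ is compact, the function $K$ of section III is still locally bounded, and that section applies unchanged. The computation of section IV then shows that ${\rm gv}_I(F)$ is the class of $g^*(h'_1\wedge h'_I\wedge(c'_1)^q)$. By the change of variables formula, this form has the same fiber integral as $h'_1\wedge h'_I\wedge(c'_1)^q$. ∎

## Appendix: the two-dimensional case

We show that for $q=2$ the exponent in Proposition 1 of section V is optimal, and that continuity cannot be omitted from Theorem 1 of section IV. The first foliation below is a variant of the known codimension two examples with nonzero Godbillon–Vey number (cf. [Ra]).

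**Theorem A.** *There are a foliated $S^2$-bundle and a foliated $T^2$-bundle over the same closed $3$-manifold, the first with nonzero Godbillon–Vey number and the second with zero Godbillon–Vey number, which admit a measurable conjugacy $f$ belonging to $W^{1,s}$ for all $s<2$. The map $f$ is an orientation preserving diffeomorphism from the complement of two points onto the complement of a circle.*

*Proof.* Let $\Sigma$ be a closed oriented hyperbolic surface. Lift its holonomy to $SL(2,\mathbb R)$ and let $E\to\Sigma$ be the resulting flat plane bundle. In flat linear coordinates $(z_1,z_2)$, the form

$$\Lambda=z_1\,dz_2-z_2\,dz_1$$

is globally defined on $E$, and $\Lambda\wedge d\Lambda=0$.

Choose a metric on $E$. Let $y$ be the square of the norm and $N$ the unit circle bundle. Away from the zero section one has $\Lambda=y\,\omega$, where $\omega$ is a nowhere vanishing integrable $1$-form on $N$. Choose $\eta$ on $N$ with $d\omega=\eta\wedge\omega$. Then

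$$d\eta\wedge\omega=0,\qquad d\Lambda=(dy+y\,\eta)\wedge\omega,\qquad\int_N\eta\wedge d\eta\ne0. \tag{1}$$

The last assertion is Roussarie's computation [G-V], since $\omega$ defines a double cover of the weak stable foliation of the geodesic flow of $\Sigma$.

Let $v$ be a smooth function on $[0,2]$, positive on $(0,1)$, negative on $(1,2)$ and infinitely flat at $1$. Let $\theta\in S^1=\mathbb R/\mathbb Z$. On $N\times S^1\times(0,2)$ put

$$\lambda=\begin{cases}\eta+d\theta,&y<1,\\ \eta,&y>1,\end{cases}\qquad\qquad\Omega=(dy+v(y)\,\lambda)\wedge\omega. \tag{2}$$

Since $v$ is flat at $1$, the form $\Omega$ is smooth. It is decomposable and nowhere zero. From (1) one gets

$$d\Omega=\hat\eta\wedge\Omega,\qquad\hat\eta=\eta-v'(y)\,\lambda,$$

so $\Omega$ defines a foliation of codimension two. Moreover

$$d\hat\eta=-v''\,dy\wedge\lambda+(1-v')\,d\eta .$$

It follows that $\hat\eta\wedge(d\hat\eta)^2$ vanishes for $y>1$, while for $y<1$

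$$\hat\eta\wedge(d\hat\eta)^2=d\big((1-v')^2\big)\wedge d\theta\wedge\eta\wedge d\eta .$$

With the corresponding orientation, and since $v'(1)=0$,

$$\int\hat\eta\wedge(d\hat\eta)^2=\big(1-(1-v'(0))^2\big)\int_N\eta\wedge d\eta. \tag{3}$$

We now close up this foliation in two ways.

First take $v=v_0$, where $v_0(y)=y$ near $0$ and $v_0(y)=y-2$ near $2$. Let $M$ be the product of $S^1$ with the double of the unit disc bundle of $E$, the square of the norm being $y$ on one half and $2-y$ on the other. By (1), one has $\Omega=d\Lambda+d\theta\wedge\Lambda$ and $\hat\eta=-d\theta$ near the first zero section. Near the second one has $\Omega=-d\Lambda$ and $\hat\eta=0$. So both forms extend smoothly to $M$, and $\Omega$ does not vanish on the fibers. We obtain a foliated $S^2$-bundle over $\Sigma\times S^1$. Since $v_0'(0)=1$, its Godbillon–Vey number (3) is nonzero.

Next take $v=v_1$, where $v_1$ is infinitely flat at $0$ and $2$ and equals $v_0$ on $[\frac12,\frac32]$. Then $\Omega$ and $\hat\eta$ extend smoothly to $M'=N\times S^1\times\mathbb R/2\mathbb Z$. We obtain a foliated $T^2$-bundle over $\Sigma\times S^1$. Since $v_1'(0)=0$, its Godbillon–Vey number is zero.

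The vector fields $v_0\,\partial_y$ and $v_1\,\partial_y$ are complete on $(0,2)$ and vanish there only at $1$. Following their flows, we extend the identity of $[\frac12,\frac32]$ to an increasing diffeomorphism $j$ of $(0,2)$ with

$$j'\,v_0=v_1\circ j. \tag{4}$$

By (2) and (4), the fiberwise diffeomorphism ${\rm id}\times{\rm id}\times j$ of $N\times S^1\times(0,2)$ carries the first foliation to the second. This open set is saturated and conull in both $M$ and $M'$. On a fiber we obtain a measurable conjugacy $f$, which is an orientation preserving diffeomorphism from $S^2$ minus its poles onto $T^2$ minus a circle.

In polar coordinates $(r,\phi)$ about the first pole, $f(r,\phi)=(j(r^2),\phi)$. By (4),

$$\frac{d}{dr}\,j(r^2)=\frac{2\,v_1(j(r^2))}{r},$$

so $|Df|\le C/r$. The same estimate holds at the second pole. Since $f$ is bounded and smooth outside two points, it belongs to $W^{1,s}$ for every $s<2$. ∎

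## Bibliography

[A] T. Asuke: Invariance of the Godbillon–Vey class by $C^1$-diffeomorphisms for higher codimensional foliations, *J. Math. Soc. Japan* **51** (1999), 655–660.

[B] R. Bott: Lectures on characteristic classes and foliations, Lecture Notes in Math. **279**, 1–94, Springer (1972).

[Co] A. Connes: Cyclic cohomology and the transverse fundamental class of a foliation, *Geometric methods in operator algebras* (Kyoto, 1983), Pitman Res. Notes in Math. **123**, 52–144, Longman (1986).

[dR] G. de Rham: *Variétés différentiables*, Hermann (1955).

[G] É. Ghys: Sur l'invariance topologique de la classe de Godbillon–Vey, *Ann. Inst. Fourier* **37**, no. 4 (1987), 59–76.

[G-T] É. Ghys and T. Tsuboi: Différentiabilité des conjugaisons entre systèmes dynamiques de dimension 1, *Ann. Inst. Fourier* **38**, no. 1 (1988), 215–244.

[G-V] C. Godbillon and J. Vey: Un invariant des feuilletages de codimension 1, *C. R. Acad. Sci. Paris* **273** (1971), 92–95.

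[Ha] P. Hajłasz: Change of variables formula under minimal assumptions, *Colloq. Math.* **64** (1993), 93–101.

[H-H] J. Heitsch and S. Hurder: Secondary classes, Weil measures and the geometry of foliations, *J. Differential Geom.* **20** (1984), 291–309.

[H-K1] S. Hurder and A. Katok: Ergodic theory and Weil measures for foliations, *Ann. of Math.* **126** (1987), 221–275.

[H-K2] S. Hurder and A. Katok: Differentiability, rigidity and Godbillon–Vey classes for Anosov flows, *Publ. Math. IHÉS* **72** (1990), 5–61.

[H-M] S. Hencl and J. Malý: Jacobians of Sobolev homeomorphisms, *Calc. Var. Partial Differential Equations* **38** (2010), 233–242.

[R] G. Raby: Invariance des classes de Godbillon–Vey par $C^1$-difféomorphismes, *Ann. Inst. Fourier* **38**, no. 1 (1988), 205–213.

[Ra] O. H. Rasmussen: Continuous variation of foliations in codimension two, *Topology* **19** (1980), 335–349.

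[V] J. Väisälä: *Lectures on $n$-dimensional quasiconformal mappings*, Lecture Notes in Math. **229**, Springer (1971).
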